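\documentclass[oneside,reqno]{amsart}
\usepackage{amssymb,mathrsfs,enumitem}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\theoremstyle{definition}
\newtheorem{defn}{Definition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\qd}[1]{\mathtt{d}_{#1}}
\newcommand{\fp}[1]{\mathtt{f}_{#1}}
\newcommand{\vac}{\mathtt{0}}
\newcommand{\id}{\mathbf{1}}
\newcommand{\Mo}[1]{\mathcal{M}_{0,#1}}
\newcommand{\Mb}[1]{\overline{\mathcal{M}}_{0,#1}}
\newcommand{\Trf}{\operatorname{Tr}^{\mathtt{f}}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ptr}{ptr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Mon}{Mon}
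\DeclareMathOperator{\FPdim}{FPdim}

\begin{document}

\title[FC sets with finite monodromy]{FC sets with finite monodromy: four-point blocks and the integrality of quantum dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{conformal blocks, modular tensor categories, FC sets, property F}

\begin{abstract}
Bantay proved that the quantum dimensions in a local FC set are integers. We replace locality by a finiteness condition on three strands. Let $\alpha$ be a primary of a modular category, unitary or not. If the monodromy of $\alpha\otimes\alpha\otimes\beta$ is finite for every $\beta$ in the FC set generated by $\alpha$, then all squared quantum dimensions in that set are integers, and all its monodromy groups are finite. It follows that every braided fusion category with property F is weakly integral, with no assumption on pivotal structures.
\end{abstract}

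\maketitle

\section{Introduction}

An FC set is a set of primaries of a conformal model that contains the vacuum and is closed under fusion. Such sets were studied by Bantay \cite{Bantay} as the input of orbifold deconstruction. The main theorem of that paper says that in a unitary model the members of a local FC set have integer quantum dimensions, a fact that also follows from Deligne's work on symmetric categories \cite{Deligne}. Locality means that the monodromy of any two members is trivial, so that the pure braid groups act trivially on their tensor products. Our aim is to find out how much monodromy can be allowed before integrality is lost.

The expected answer is the conjecture of Naidu and Rowell \cite{NR}. It predicts that a braided fusion category has property F (all its braid group images are finite) exactly when it is weakly integral (all its simple objects have integer squared Frobenius--Perron dimension). Weak integrality is known to imply property F for weakly group-theoretical categories \cite{GN}. The opposite implication is the one that extends Bantay's theorem. It was recently proved by Li and Ruan \cite{LR}, and independently by Asher, Berean-Dutcher, C\'ordova, Parra-Martinez and Tuddenham \cite{ABCPT}, for categories with a pivotal structure whose dimensions are positive on the intersection of the M\"uger center with the adjoint subcategory. This covers modular and pseudo-unitary categories. Li and Ruan show that the general case would follow from the existence of pivotal structures on all braided fusion categories, which is an open problem. Both proofs assume finiteness on arbitrarily many strands.

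We remove the pivotal and positivity hypotheses, and we reduce the number of strands to three. Let $\alpha$ be a primary of any modular category, and let $\g$ be the FC set it generates. Suppose that the pure braid group $P_3$ has finite image on $\alpha\otimes\alpha\otimes\beta$ for each $\beta\in\g$. We prove that $\qd\gamma^2\in\mathbb Z$ for all $\gamma\in\g$, and that $\qd\gamma\in\mathbb Z$ unless the monodromy of $\gamma$ with some member of $\g$ equals $-1$. This contains Bantay's theorem. The three-strand hypothesis is new even for unitary models, and it cannot be lowered to two strands. Since every braided fusion category lifts to an FC set, we obtain the implication from property F to weak integrality in full generality. We do not prove the converse implication.

As in \cite{LR,ABCPT}, Galois conjugation reduces the problem to comparing quantum and Frobenius--Perron dimensions, and the comparison uses the primary $w$ that realizes the Frobenius--Perron character. The positivity hypothesis of those papers serves to place $w$ in a subcategory with finite monodromy. Here nothing is assumed about $w$. We show instead that unitarity of the blocks of $\g$ survives the insertion of three arbitrary primaries, and then give a trace argument that needs only these three insertions. The first step uses harmonic metrics. These were applied to the blocks of general fusion categories by Godfard \cite{GodfardHodge,Godfard}, and our computation on boundary curves follows Fakhruddin's treatment of conformal block divisors \cite{Fakhruddin}. The second step adapts ideas of Gohm and K\"ostler \cite{GK} and of Conti and Lechner \cite{CL} on traces of the infinite braid group.

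Section \ref{sec:prelim} fixes the notation. Section \ref{sec:energy} attaches an energy to each four-point block and derives a linear relation between these energies. Section \ref{sec:prop} uses the relation to pass from four-point blocks to all blocks, and Section \ref{sec:trace} contains the trace argument. Section \ref{sec:int} draws the arithmetic conclusions. The principal results are Theorem \ref{thm:main} on integrality, Theorem \ref{thm:finite} on the finiteness of monodromy, and Corollary \ref{cor:F} on braided fusion categories.

\section{Preliminaries}\label{sec:prelim}

We work in a strict modular category over $\mathbb C$, not assumed to be unitary; see \cite{BK,EGNO,Turaev} for the facts recalled below. Its simple objects are called primaries, $\vac$ is the vacuum and $\overline p$ is the conjugate of $p$. The primaries form a basis of the Verlinde algebra $\mathcal V$, with structure constants $N_{pq}^r$. The quantum dimension $\qd p=\qd{\overline p}$ is a non-zero real algebraic integer. It need not agree with the Frobenius--Perron dimension $\fp p=\fp{\overline p}>0$. The twists $\omega(p)$ are roots of unity \cite{Vafa}, and we fix $N\geq1$ with $\omega(p)^N=1$ for all $p$.

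We write $c_{X,Y}$ for the braiding and $M_{X,Y}=c_{Y,X}c_{X,Y}$ for the monodromy. On the summands $r$ of $p\otimes q$, the operator $M_{p,q}$ is the scalar $\omega(r)/\omega(p)\omega(q)$, so $M_{p,q}^N=\id$. For $\phi\in\End(X)$, let $\tr_p\phi$ be the ordinary trace of $\phi$ on $\Hom(p,X)$. The quantum trace and the Frobenius--Perron trace are
\begin{equation}\label{eq:traces}
\Tr\phi=\sum_p\qd p\tr_p\phi,\qquad \Trf\phi=\sum_p\fp p\tr_p\phi .
\end{equation}
The fusion rules give $\Trf(\phi\otimes\id_Y)=\fp Y\Trf\phi$. We denote by $\ptr$ the partial quantum trace over the last tensor factor. For primaries $p,q$ and $\phi\in\End(p\otimes q)$,
\begin{equation}\label{eq:ptr}
\ptr c_{p,p}=\omega(p)\id_p,\qquad \ptr\phi=\frac{\Tr\phi}{\qd p}\id_p,\qquad \Tr M_{p,q}^{-1}=\Tr M_{\overline p,q}.
\end{equation}

By modularity, the maps $\rho_p(q)=\Tr M_{p,q}/\qd p$ are all the characters of $\mathcal V$. Hence there is a primary $w$ with
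\begin{equation}\label{eq:w}
\Tr M_{w,p}=\Tr M_{p,w}=\qd w\fp p
\end{equation}
for all $p$. By naturality of the monodromy, every $\phi\in\End(X)$ satisfies
\begin{equation}\label{eq:axis}
\Tr\bigl((\id_w\otimes\phi)M_{w,X}\bigr)=\qd w\Trf\phi .
\end{equation}

An FC set $\g$ is a set of primaries that contains $\vac$ and all constituents of products of its members. It is automatically closed under conjugation. The FC set generated by $\alpha$ consists of the constituents of the powers $\alpha^k$, $k\geq0$.

\begin{defn}
The monodromy group $\Mon(p_1,\dots,p_n)$ is the image of the pure braid group $P_n$ in $\Aut(p_1\otimes\dots\otimes p_n)$. An FC set $\g$ is local if $M_{\beta,\gamma}=\id$ for all $\beta,\gamma\in\g$.
\end{defn}

For unitary models this notion of locality agrees with Bantay's, by the criterion in \cite[Section 7]{Bantay}.

\begin{defn}
A finite-dimensional representation, or local system, is of unitary type if its semisimplification is unitarizable, that is, has bounded image.
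\end{defn}

Representations with finite image are of unitary type. Neither property is affected by tensoring with a character of finite order. Both may be tested on a subgroup of finite index, because semisimple representations stay semisimple on such a subgroup.

For $n\geq3$, the space of conformal blocks
\[
V(p_1,\dots,p_n)=\Hom(\vac,p_1\otimes\dots\otimes p_n)
\]
carries an action of the mapping class group of the sphere with $n$ boundary circles \cite[Chapter 5]{BK}. This group is the direct product of $\pi_1(\Mo n)$ and the group $\mathbb Z^n$ of boundary twists, which act by $N$-th roots of unity. A choice of splitting makes $V(p_1,\dots,p_n)$ a local system on the moduli space $\Mo n$. Another choice changes it by a character of finite order. We use three standard properties.

\begin{enumerate}[label=(B\arabic*)]
\item Up to a character of finite order, permuting the labels amounts to applying the corresponding automorphism of $\Mo n$.
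\item Up to scalars that are $N$-th roots of unity, the monodromy of $V(\overline q,p_1,\dots,p_n)$ is the action of $P_n$ on $\Hom(q,p_1\otimes\dots\otimes p_n)$. In particular, $V(\vac,p,q,r)$ has finite monodromy.
\item Cutting the sphere along disjoint curves writes $V$ as a direct sum, over all labellings of the cuts by primaries, of tensor products of the spaces of the pieces. The decomposition is equivariant for the mapping class groups of the pieces. On each summand, the Dehn twist along a cut acts by an $N$-th root of unity.
\end{enumerate}

\section{The energy of conformal blocks}\label{sec:energy}

Let $n\geq4$. The moduli space $\Mb n$ of stable curves is smooth and projective, and its boundary $D$ is a simple normal crossing divisor. An F-curve is the closure $F$ of a one-dimensional stratum $F^\circ\cong\Mo4$. The curves parametrized by $F^\circ$ have one component with four special points, and these divide the markings into four non-empty sets $I_1,\dots,I_4$. The F-curves span $H_2(\Mb n,\mathbb R)$ \cite{Keel}.

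Fix primaries $p_1,\dots,p_n$ and put $V=V(p_1,\dots,p_n)$. Given $F$, let $A_k=\prod_{i\in I_k}p_i\in\mathcal V$. We say that a quadruple $x=(x_1,\dots,x_4)$ of primaries occurs in $(A_1,\dots,A_4)$, or along $F$, with multiplicity $m(x)$ equal to the product of the coefficients of $x_k$ in $A_k$.

By Kawamata's covering theorem \cite[Theorem 1-1-1]{KMM}, there is a finite Galois cover $\pi\colon Y\to\Mb n$ such that $Y$ is smooth, connected and projective, and all ramification indices over $D$ are divisible by $N$. Let $G$ be its Galois group. By (B3), the local monodromies of $V$ around $D$ have order dividing $N$. So $\pi^*V$ extends uniquely to a local system $L$ on $Y$, and $g^*L\cong L$ for $g\in G$. The monodromy group of $L$ has finite index in that of $V$. Hence $L$ has finite monodromy, or is of unitary type, exactly when the same holds for $V$.

\begin{lem}\label{lem:restrict}
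Let $C$ be the normalization of a component of $\pi^{-1}(F)$, and let $u\colon C\to F$ be the induced map. Over $u^{-1}(F^\circ)$, the pullback $L|_C$ is a direct sum of local systems $u^*V(x)\otimes\chi$, where the $\chi$ are characters of finite order and each quadruple $x$ appears $m(x)$ times.
\end{lem}

\begin{proof}
Let $r\colon T\to F^\circ$ be a tubular neighbourhood of $F^\circ$ in $\Mb n$, whose fibres are polydiscs meeting $D$ in their coordinate hyperplanes. The $n-4$ curves that are pinched along $F^\circ$ cut the sphere into one four-holed sphere and some pairs of pants. The group $\pi_1(T\setminus D)$ acts through the Dehn twists along these curves and the mapping classes of the four-holed piece. By (B3), the restriction of $V$ to $T\setminus D$ is therefore a direct sum of local systems $r^*V(x)\otimes\chi$ with $\chi$ of finite order. Counting the blocks on the pairs of pants shows that $x$ appears $m(x)$ times.

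Let $T'$ be the component of $\pi^{-1}(T)$ that contains the image of $u^{-1}(F^\circ)$. The map $\pi_1(T'\setminus\pi^{-1}D)\to\pi_1(T')$ is onto. Its kernel acts trivially on $L$ and on each $\pi^*r^*V(x)$, since these are defined on all of $T'$. So it acts trivially on the character $\chi$ of every non-zero summand. The decomposition thus extends over $T'$, and we pull it back to $C$.
\end{proof}

We recall some facts about harmonic metrics \cite{Corlette}, \cite[Section 1]{Simpson}. Let $L$ be any local system on a smooth connected projective variety. Its semisimplification has a harmonic metric. The flat connection is then the sum of a metric connection and $\theta+\theta^*$, where the Higgs field $\theta$ has type $(1,0)$ and is closed for the metric connection. The real $(1,1)$-form $\mathrm i\tr(\theta\wedge\theta^*)$ is closed and semipositive, and it vanishes only where $\theta$ does. It does not depend on the choice of harmonic metric. Let $\varepsilon(L)$ be its class in real cohomology.

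Harmonic bundles are semisimple, and they are preserved by direct sums, unitary twists and pullbacks. This gives the following properties, the last one by integrating against a power of a K\"ahler form.

\begin{enumerate}[label=(E\arabic*)]
\item The class $\varepsilon$ is additive on direct sums, and is unchanged by tensoring with a character of finite order.
\item It commutes with pullback along morphisms of smooth projective varieties.
\item It has non-negative degree on curves, and $\varepsilon(L)=0$ if and only if $L$ is of unitary type.
\end{enumerate}

\begin{defn}
The energy of the four-point block $V(p_1,p_2,p_3,p_4)$ is
\[
e(p_1,p_2,p_3,p_4)=\frac{\deg\varepsilon(L)}{\deg\pi},
\]
with $\pi$ and $L$ as above for $n=4$. We extend $e$ to a multilinear form on $\mathcal V$.
\end{defn}

By (E2), the energy can be computed on any finite cover of $\Mb4$ over which the block extends. It is symmetric by (B1) and (E1). On primaries it is non-negative, and it vanishes exactly when the block is of unitary type. Zero blocks have energy zero.

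\begin{prop}\label{prop:E}
There is a class $E\in H^2(\Mb n,\mathbb R)$ such that
\begin{equation}\label{eq:EF}
E\cdot F=e(A_1,A_2,A_3,A_4)
\end{equation}
for every F-curve $F$. If $E=0$, then $V$ is of unitary type.
\end{prop}

\begin{proof}
The class $\varepsilon(L)$ is $G$-invariant, so it equals $\pi^*E$ for a unique real class $E$ on $\Mb n=Y/G$. With $C$ and $u$ as in Lemma \ref{lem:restrict}, (E2) gives $E\cdot F=\deg\varepsilon(L|_C)/\deg u$. This ratio is unchanged if $C$ is replaced by a finite cover. Choose a cover on which all the characters $\chi$ are trivial and all the $V(x)$ extend. Then Lemma \ref{lem:restrict} and (E1) give $E\cdot F=\sum_xm(x)e(x)$, which is Eq.\eqref{eq:EF}. The last claim follows from (E3).
\end{proof}

On $\Mb5$, let $F_{ij}$ be the F-curve whose partition has the part $\{i,j\}$. Both $F_{12}+F_{34}$ and $F_{13}+F_{24}$ are fibres of the map to $\Mb4$ that forgets the fifth point. Hence
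\begin{equation}\label{eq:keel}
[F_{12}]+[F_{34}]=[F_{13}]+[F_{24}].
\end{equation}

\begin{cor}
For all $a,b,c,d,y\in\mathcal V$,
\begin{equation}\label{eq:five}
e(ab,c,d,y)+e(a,b,cd,y)=e(ac,b,d,y)+e(a,c,bd,y).
\end{equation}
\end{cor}

\begin{proof}
For primaries, pair Eq.\eqref{eq:keel} with the class $E$ of $V(a,b,c,d,y)$. The general case follows by multilinearity.
\end{proof}

There is a similar class that detects finite monodromy. It rests on two further results, which are needed for Theorem \ref{thm:finite} but not for Theorem \ref{thm:main}. First, the genus zero mapping class group representations of a ribbon fusion category are semisimple \cite[Theorem 1.1]{Godfard}. Second, a semisimple local system on a smooth projective variety $Y$ has a Shafarevich morphism \cite{Eyssidieux,DY}. This is a morphism $\mathrm{sh}$ from $Y$ to a projective variety, which contracts an irreducible closed subvariety to a point exactly when the local system has finite monodromy on its normalization.

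\begin{prop}\label{prop:H}
There is a class $H\in H^2(\Mb n,\mathbb R)$ such that $H\cdot F\geq0$ for every F-curve $F$, with equality exactly when all four-point blocks occurring along $F$ have finite monodromy. If $H=0$, then $V$ has finite monodromy.
\end{prop}

\begin{proof}
Since $V$ is semisimple, so is $L$. Let $h$ be the pullback of an ample class under its Shafarevich morphism, and define $H$ by $\pi^*H=\sum_{g\in G}g^*h$. The class $h$ has non-negative degree on curves, and degree zero exactly on the contracted ones. By Lemma \ref{lem:restrict}, any given component of $\pi^{-1}(F)$ is contracted if and only if all $V(x)$ with $m(x)>0$ have finite monodromy. This proves the first claim. If $H=0$, then every curve in $Y$ is contracted. So $\mathrm{sh}$ is constant, and $L$ has finite monodromy.
\end{proof}

\section{From four-point blocks to all blocks}\label{sec:prop}

In this section $\alpha$ is a primary and $\g$ is the FC set it generates.

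\begin{lem}\label{lem:gen}
If $V(\alpha,\alpha,\beta,\gamma)$ is of unitary type for all $\beta,\gamma\in\g$, then so is every four-point block with labels in $\g$. The same holds with ``finite monodromy'' in place of ``unitary type''.
\end{lem}

\begin{proof}
Call a quadruple of primaries good if its block has the property in question. This notion is symmetric by (B1). Pair Eq.\eqref{eq:keel} with the class $E$, respectively $H$, of $V(\alpha,b,c,d,y)$. All four terms are non-negative, which gives the following rule.
\begin{quote}
If all quadruples occurring in $(\alpha c,b,d,y)$ and in $(\alpha,c,bd,y)$ are good, then so are all those occurring in $(\alpha b,c,d,y)$.
\end{quote}

Suppose that $y\in\g$ is such that $(\alpha,c,d,y)$ is good for all $c,d\in\g$. We claim that $(b,c,d,y)$ is good for all constituents $b$ of $\alpha^k$ and all $c,d\in\g$. For $k=0$ this holds by (B2). Assume it for $k$, and let $b$ be a constituent of $\alpha^k$. The quadruples in $(\alpha c,b,d,y)$ are good by induction, and those in $(\alpha,c,bd,y)$ by the assumption on $y$. The rule gives the claim for $k+1$. Thus $(b,c,d,y)$ is good for all $b,c,d\in\g$.

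By hypothesis we may take $y=\alpha$. The conclusion then says that every $y\in\g$ satisfies the assumption of the previous paragraph, and the lemma follows.
\end{proof}

\begin{thm}\label{thm:finite}
If $\Mon(\alpha,\alpha,\beta)$ is finite for every $\beta\in\g$, then $\Mon(\gamma_1,\dots,\gamma_n)$ is finite for all $n$ and all $\gamma_1,\dots,\gamma_n\in\g$.
\end{thm}

\begin{proof}
By (B2) and Lemma \ref{lem:gen}, all four-point blocks with labels in $\g$ have finite monodromy. For a block with four or more labels, all in $\g$, the class $H$ therefore vanishes on every F-curve. So $H=0$, and the block has finite monodromy by Proposition \ref{prop:H}. Now (B2) gives the claim for $n\geq3$, and for $n=2$ it follows from $M_{p,q}^N=\id$.
\end{proof}

The next result allows labels outside $\g$. Here we need the actual values of the energy, and not only its zeros.

\begin{prop}\label{prop:insert}
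Suppose that $V(\alpha,\alpha,\beta,\gamma)$ is of unitary type for all $\beta,\gamma\in\g$. Then $V(p,q,r,\gamma_1,\dots,\gamma_n)$ is of unitary type for arbitrary primaries $p,q,r$, all $n\geq1$ and all $\gamma_1,\dots,\gamma_n\in\g$.
\end{prop}

\begin{proof}
Consider the element
\[
R=\Bigl(\sum_{\gamma\in\g}\fp\gamma^2\Bigr)^{-1}\sum_{\gamma\in\g}\fp\gamma\,\gamma
\]
of $\mathcal V$. It satisfies $\gamma R=\fp\gamma R$ for $\gamma\in\g$, so $R^2=R$. We have $e(R,R,R,p)=0$ for every primary $p$. For $p\in\g$ this is Lemma \ref{lem:gen}, and for $p\notin\g$ the blocks involved are zero.

Let $x,y,z$ lie in the ideal $R\mathcal V$. Eq.\eqref{eq:five} with arguments $R,R,x,y,z$ reads
\[
e(R,x,y,z)+e(R,R,xy,z)=e(x,R,y,z)+e(R,x,y,z).
\]
By symmetry, $e(R,x,y,z)=e(R,R,xy,z)$. Applying this identity again, now to the triple $xy,z,R$, gives
\[
e(R,x,y,z)=e(R,xy,z,R)=e(R,R,xyz,R)=0 .
\]
In particular $e(R,Rp,Rq,Rr)=0$ for all primaries $p,q,r$. All coefficients of $Rp$ are non-negative, and the coefficient of $p$ is positive. Since $e\geq0$ on primaries, we conclude that
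\begin{equation}\label{eq:null}
e(\gamma,p,q,r)=0\qquad\text{for all }\gamma\in\g\text{ and all primaries }p,q,r .
\end{equation}

Now take any F-curve for the block $V(p,q,r,\gamma_1,\dots,\gamma_n)$. One of its four parts contains none of the first three markings, so the corresponding $A_k$ is a combination of members of $\g$. By Eqs.\eqref{eq:EF} and \eqref{eq:null}, the class $E$ vanishes on this curve. Hence $E=0$, and Proposition \ref{prop:E} applies.
\end{proof}

\section{The Frobenius--Perron trace}\label{sec:trace}

Fix a primary $\gamma$, and let $w$ be the primary of Eq.\eqref{eq:w}. We first compute the Frobenius--Perron trace of long cycles. For an object $U$, define $t_U\in\Aut(w\otimes U\otimes\gamma)$ by
\[
t_U=(c_{w,U}\otimes\id_\gamma)^{-1}(\id_U\otimes M_{w,\gamma})(c_{w,U}\otimes\id_\gamma).
\]
Then $t_U^N=\id$. For $\phi\in\End(U\otimes\gamma)$ and $j\in\mathbb Z$, put
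\[
T_j^U(\phi)=\Tr\bigl((\id_w\otimes\phi)(M_{w,U}\otimes\id_\gamma)\,t_U^{\,j}\bigr).
\]
This has period $N$ in $j$. Taking the partial trace over $\gamma$ and using Eq.\eqref{eq:axis}, we get
\begin{equation}\label{eq:T0}
T_0^U(\phi)=\qd w\Trf(\ptr\phi).
\end{equation}

\begin{lem}\label{lem:cycle}
Let $m\geq0$, and let $s_i$ be the braiding of the $i$-th and $(i+1)$-th copies of $\gamma$ in $U\otimes\gamma^{\otimes(m+1)}$. For $\phi\in\End(U\otimes\gamma)$,
\[
\qd w\Trf\bigl(s_m\cdots s_1(\phi\otimes\id)\bigr)=\omega(\gamma)^m\,T^U_{m+1}(\phi).
\]
\end{lem}

\begin{proof}
We omit identity factors. The hexagon axioms give $M_{w,U\otimes\gamma}=M_{w,U}\,t_U$. By Eq.\eqref{eq:axis}, this proves the case $m=0$.

Let $s$ be the braiding of the last two factors of $w\otimes U\otimes\gamma\otimes\gamma$. The braid relation $\sigma_1^{-1}\sigma_2^2\sigma_1=\sigma_2\sigma_1^2\sigma_2^{-1}$ gives $t_{U\otimes\gamma}=s\,t_U\,s^{-1}$. Using the cyclicity of the trace, and then Eq.\eqref{eq:ptr} on the last factor, we find
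\begin{align*}
T_j^{U\otimes\gamma}(s\phi)&=\Tr\bigl(s\,\phi\,M_{w,U\otimes\gamma}\,s\,t_U^{\,j}\,s^{-1}\bigr)
=\Tr\bigl(\phi\,M_{w,U\otimes\gamma}\,s\,t_U^{\,j}\bigr)\\
&=\omega(\gamma)\Tr\bigl(\phi\,M_{w,U\otimes\gamma}\,t_U^{\,j}\bigr)=\omega(\gamma)\,T^U_{j+1}(\phi).
\end{align*}
By the case $m=0$, the left-hand side in the lemma equals $T_1^{U\otimes\gamma^{\otimes m}}(s_m\cdots s_1\phi)$. Applying the recursion $m$ times completes the proof.
\end{proof}

For the rest of this section we assume:
\begin{equation}\label{eq:hyp}
V(p,w,w,\gamma,\dots,\gamma)\text{ is of unitary type for all }p\text{ and any number of }\gamma\text{'s}.
\end{equation}
Let $W_n=w\otimes w\otimes\gamma^{\otimes n}$. Let $\Gamma_n$ be the group of braids on $n+2$ strands whose permutation fixes each of the first two strands. It acts on $W_n$ and contains $P_{n+2}$ with finite index. By (B2) and \eqref{eq:hyp}, its representations on the spaces $\Hom(p,W_n)$ are of unitary type.

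Adding a strand on the right embeds $\Gamma_n$ in $\Gamma_{n+1}$. The functions
\[
\tau(g)=\Trf(g)/\fp{W_n}\qquad(g\in\Gamma_n)
\]
are compatible with these embeddings, so they define a class function on $\Gamma=\bigcup_n\Gamma_n$ with $\tau(1)=1$. It is positive definite, because on each $\Gamma_n$ it is a positive combination of characters of unitary representations. The GNS construction gives a von Neumann algebra $\mathscr A$, generated by a unitary representation of $\Gamma$, with a faithful normal tracial state extending $\tau$. We use the same letters for braids and for their images in $\mathscr A$.

Let $s_k\in\Gamma_{k+1}$ exchange the $k$-th and $(k+1)$-th copies of $\gamma$. Let $\mathscr A_k$ be the commutant of $\{s_j\mid j>k\}$ in $\mathscr A$. It contains $\Gamma_k$, and $\mathscr A_k\subseteq\mathscr A_{k+1}$. The trace-preserving conditional expectation $\mathbb E_k\colon\mathscr A\to\mathscr A_k$ is normal and $\mathscr A_k$-bilinear. It satisfies $\mathbb E_k\mathbb E_{k+1}=\mathbb E_k$, and $\mathbb E_k(s_jxs_j^{-1})=\mathbb E_k(x)$ for $j>k$. Put
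\[
z_k=\mathbb E_k(s_k).
\]
The next lemma is a version, for this algebra, of properties of the partial trace of a braid generator studied in \cite{CL}; see also \cite{GK}.

\begin{lem}\label{lem:z}
We have $z_{k+1}=s_kz_ks_k^{-1}=s_k^{-1}z_ks_k$, and $z_1$ is normal. For $x\in\mathscr A_k$ and $m\geq0$,
\begin{equation}\label{eq:moments}
\tau(s_{k+m-1}\cdots s_k\,x)=\tau(z_k^mx).
\end{equation}
\end{lem}

\begin{proof}
Fix a sign $\epsilon=\pm1$. Put $b_k=s_k$, and $b_j=s_j^\epsilon b_{j-1}s_j^{-\epsilon}$ for $j>k$. Thus $b_j=us_ku^{-1}$ with $u=s_j^\epsilon\cdots s_{k+1}^\epsilon$. For $k<i<j$, the element $u^{-1}s_iu=s_{i+1}$ commutes with $s_k$, so $s_i$ commutes with $b_j$. Hence any weak$^*$ cluster point $b$ of the unitaries $b_j$ lies in $\mathscr A_k$. Since $\mathbb E_k(b_j)=z_k$ for all $j$, we get $b=\mathbb E_k(b)=z_k$. On the other hand, for $j>k$,
\[
\mathbb E_{k+1}(b_j)=\mathbb E_{k+1}(b_{k+1})=\mathbb E_{k+1}(s_k^{-\epsilon}s_{k+1}s_k^{\epsilon})=s_k^{-\epsilon}z_{k+1}s_k^{\epsilon}.
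\]
So $z_k=b=\mathbb E_{k+1}(b)=s_k^{-\epsilon}z_{k+1}s_k^{\epsilon}$ for both signs, which is the first claim.

These relations give
\begin{align*}
\mathbb E_1(s_2^{-1}s_1)&=\mathbb E_1(z_2^*s_1)=\mathbb E_1(s_1z_1^*)=z_1z_1^*,\\
\mathbb E_1(s_1s_2^{-1})&=\mathbb E_1(s_1z_2^*)=\mathbb E_1(z_1^*s_1)=z_1^*z_1 .
\end{align*}
The braids $s_2^{-1}s_1$ and $s_1s_2^{-1}$ are conjugate by $s_2$, so $z_1$ is normal.

Finally, let $m\geq1$. Since $s_{k+m-2}\cdots s_kx\in\mathscr A_{k+m-1}$, we may replace $s_{k+m-1}$ by $z_{k+m-1}$ on the left of Eq.\eqref{eq:moments}. Using $z_{j+1}s_j=s_jz_j$ repeatedly, we obtain $\tau(s_{k+m-2}\cdots s_k\,z_kx)$. As $z_kx\in\mathscr A_k$, Eq.\eqref{eq:moments} follows by induction on $m$.
\end{proof}

\begin{lem}\label{lem:y}
The operator $y=\fp\gamma\,\omega(\gamma)^{-1}z_1$ is unitary, and for $g\in\Gamma_1$
\begin{equation}\label{eq:y}
\tau(y^{-1}g)=\frac{\Trf(\ptr g)}{\fp w^2\fp\gamma}.
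\end{equation}
\end{lem}

\begin{proof}
Put $y_k=\fp\gamma\,\omega(\gamma)^{-1}z_k$. Eq.\eqref{eq:moments} and Lemma \ref{lem:cycle}, with $U=W_{k-1}$, give
\begin{equation}\label{eq:periodic}
\tau(y_k^mg)=\frac{T^U_{m+1}(g)}{\qd w\fp{W_k}}\qquad(g\in\Gamma_k,\ m\geq0).
\end{equation}
The right-hand side has period $N$ in $m$, so $\tau((y_k^N-1)g)=0$ for all $g\in\Gamma_k$. By Lemma \ref{lem:z}, $y_k$ is conjugate to $y$ by an element of $\Gamma_k$. Therefore $\tau((y^N-1)g)=0$ for all $g\in\Gamma_k$ and all $k$. The span of $\Gamma$ is weak$^*$ dense in $\mathscr A$ and $\tau$ is faithful, so $y^N=1$. A normal operator of finite order is unitary. Taking $k=1$ and $m=N-1$ in Eq.\eqref{eq:periodic}, and using Eq.\eqref{eq:T0}, gives Eq.\eqref{eq:y}.
\end{proof}

We finish by computing one trace in two ways. The same braid plays this role in \cite{ABCPT}, where all three strands carry the label $w$.

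\begin{prop}\label{prop:dim}
Under the assumption \eqref{eq:hyp}, one has $\qd\gamma^2=\fp\gamma^2$.
\end{prop}

\begin{proof}
Consider the pure braids $g_2=\sigma_2^2$ and $g_1=\sigma_1^{-1}\sigma_2^2\sigma_1$ acting on $W_1=w\otimes w\otimes\gamma$. In each of them, $\gamma$ goes around one of the two copies of $w$. By Eqs.\eqref{eq:ptr} and \eqref{eq:w}, $\ptr g_2=\fp\gamma\id$. The operator $\ptr g_1$ is its conjugate by $c_{w,w}$, so it also equals $\fp\gamma\id$. Eq.\eqref{eq:y} now gives $\tau(y^{-1}g_i)=1$ for $i=1,2$.

Since $y$ and $g_i$ are unitary, $\tau((g_i-y)^*(g_i-y))=0$. Thus $g_1=y=g_2$ in $\mathscr A$, and $g=g_1g_2^{-1}$ has $\tau(g)=1$. In other words,
\[
\sum_p\fp p\bigl(\dim\Hom(p,W_1)-\tr_pg\bigr)=0 .
\]
The eigenvalues of $g$ on $\Hom(p,W_1)$ have modulus one, so every term has non-negative real part. It follows that $\tr_pg=\dim\Hom(p,W_1)$ for all $p$. By Eq.\eqref{eq:traces},
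\[
\Tr g=\qd w^2\qd\gamma .
\]

On the other hand, $g=\sigma_2(\sigma_1^2\sigma_2^{-2})\sigma_2^{-1}$. So $\Tr g$ is the trace of $(M_{w,\gamma}\otimes\id_w)(\id_w\otimes M_{\gamma,w}^{-1})$ on $w\otimes\gamma\otimes w$. By Eqs.\eqref{eq:ptr} and \eqref{eq:w},
\[
\Tr g=\frac{\Tr M_{w,\gamma}\,\Tr M_{\gamma,w}^{-1}}{\qd\gamma}=\frac{\qd w^2\fp\gamma^2}{\qd\gamma}.
\]
Comparing the two values proves the claim.
\end{proof}

\section{Integrality of quantum dimensions}\label{sec:int}

Propositions \ref{prop:insert} and \ref{prop:dim} combine to give the following.

\begin{thm}\label{thm:unitary}
Let $\g$ be the FC set generated by a primary $\alpha$. If $V(\alpha,\alpha,\beta,\gamma)$ is of unitary type for all $\beta,\gamma\in\g$, then $\qd\gamma^2=\fp\gamma^2$ for all $\gamma\in\g$.
\end{thm}

\begin{proof}
Proposition \ref{prop:insert} with $q=r=w$ shows that \eqref{eq:hyp} holds for every $\gamma\in\g$.
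\end{proof}

Unlike unitarity, finiteness of the monodromy is preserved by Galois conjugation. This leads to the main result.

\begin{thm}\label{thm:main}
Let $\g$ be the FC set generated by a primary $\alpha$ of a modular category. Suppose that $\Mon(\alpha,\alpha,\beta)$ is finite for every $\beta\in\g$. Then for every $\gamma\in\g$:
\begin{enumerate}[label=\textup{\arabic*)}]
\item $\qd\gamma^2=\fp\gamma^2$ is a rational integer;
\item $\qd\gamma$ is a rational integer, unless $M_{\beta,\gamma}=-\id$ for some $\beta\in\g$.
\end{enumerate}
\end{thm}

\begin{proof}
Let $\sigma$ be an automorphism of the field $\mathbb C$. Applying $\sigma$ to all structure constants gives a modular category with the same fusion rules, hence with the same $\fp p$. Its quantum dimensions are $\sigma(\qd p)$, and its monodromy groups are isomorphic to the original ones. By (B2), Theorem \ref{thm:unitary} applies to it, so $\sigma(\qd\gamma^2)=\fp\gamma^2$. This holds for every $\sigma$, including the identity. Thus the algebraic integer $\qd\gamma^2=\fp\gamma^2$ is rational, which proves 1).

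For 2) we need two observations. First, let $\beta,\gamma\in\g$. Since $|\qd\delta|=\fp\delta$ on $\g$, all non-zero terms of $\sum_\delta N_{\beta\gamma}^\delta\qd\delta=\qd\beta\qd\gamma$ have the same sign. The trace $\Tr M_{\beta,\gamma}$ is the same sum with each term multiplied by the corresponding eigenvalue of $M_{\beta,\gamma}$, a root of unity. Hence, for either sign,
\begin{equation}\label{eq:sign}
\Tr M_{\beta,\gamma}=\pm\qd\beta\qd\gamma\quad\text{if and only if}\quad M_{\beta,\gamma}=\pm\id .
\end{equation}

Second, if $\delta\in\g$ has $M_{\delta,\delta}=\id$, then $\qd\delta\in\mathbb Z$. This follows from \cite{Deligne}, but there is also a short direct argument. Since $c_{\delta,\delta}$ is an involution, $\omega(\delta)^2=1$ and the symmetric groups act on the powers of $\delta$. For an odd prime $\ell$, every $\ell$-cycle has quantum trace $\omega(\delta)^{\ell-1}\qd\delta=\qd\delta$ on $\delta^{\otimes\ell}$. The subobject fixed by such a cycle therefore has dimension $(\qd\delta^\ell+(\ell-1)\qd\delta)/\ell$, and this must be an algebraic integer. With $m=\qd\delta^2\in\mathbb Z$, we get $m^{(\ell-1)/2}\equiv1\pmod\ell$ for all odd primes $\ell\nmid m$. So $m$ is a square modulo almost all primes, and hence is a perfect square.

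Now suppose that $\qd\gamma\notin\mathbb Z$, and choose $\sigma$ with $\sigma(\qd\gamma)=-\qd\gamma$. The map $\chi(\delta)=\sigma(\qd\delta)$ is a character of the subalgebra $\mathcal V_\g$ spanned by $\g$. Let $\g_0$ be the set of those $\delta\in\g$ with $M_{\delta,\beta}=\id$ for all $\beta\in\g$. By the second observation, $\chi(\overline\delta)=\qd\delta$ for $\delta\in\g_0$.

Distinct characters $\chi_1,\chi_2$ of $\mathcal V_\g$ satisfy $\sum_{\delta\in\g}\chi_1(\delta)\chi_2(\overline\delta)=0$. Together with Eq.\eqref{eq:sign}, this shows that for $\delta\in\g$ the sum $\sum_{\beta\in\g}\qd\beta\rho_\delta(\beta)$ equals $\sum_{\beta\in\g}\qd\beta^2$ if $\delta\in\g_0$, and vanishes otherwise. Using $\qd\beta\rho_\beta(\delta)=\qd\delta\rho_\delta(\beta)$, we obtain
\[
\sum_{\beta\in\g}\qd\beta^2\sum_{\delta\in\g}\rho_\beta(\delta)\chi(\overline\delta)
=\sum_{\delta\in\g}\qd\delta\chi(\overline\delta)\sum_{\beta\in\g}\qd\beta\rho_\delta(\beta)
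=\sum_{\delta\in\g_0}\qd\delta^2\sum_{\beta\in\g}\qd\beta^2>0 .
\]
By orthogonality again, $\rho_\beta$ restricts to $\chi$ for some $\beta\in\g$. Then $\Tr M_{\beta,\gamma}=-\qd\beta\qd\gamma$, and $M_{\beta,\gamma}=-\id$ by Eq.\eqref{eq:sign}.
\end{proof}

\begin{cor}\label{cor:odd}
Let $\g$ be any FC set such that $\Mon(\alpha,\alpha,\beta)$ is finite and $M_{\alpha,\beta}$ has odd order for all $\alpha,\beta\in\g$. Then all quantum dimensions in $\g$ are integers. In particular, this holds for local FC sets.
\end{cor}

\begin{proof}
Apply Theorem \ref{thm:main} to each $\alpha\in\g$. For a local set, all the monodromy groups are trivial.
\end{proof}

\begin{rem}
Two strands are not enough in Theorem \ref{thm:main}, since $\Mon(\alpha,\beta)$ is always finite. Nor is it enough to take $\beta=\alpha$. For the spin $\frac12$ primary of the $SU(2)$ model at level $8$, the group $\Mon(\alpha,\alpha,\alpha)$ is finite \cite{Jones}, while $\qd\alpha^2=(5+\sqrt5)/2$. The exception in part 2) does occur. The Ising model has finite monodromy groups, and its primary of dimension $\sqrt2$ has monodromy $-\id$ with the fermion.
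\end{rem}

Because no unitarity was assumed, these results apply to an arbitrary braided fusion category $\mathscr B$ over $\mathbb C$. Let $\widetilde{\mathscr B}$ be its sphericalization \cite[Remark 3.1 and Proposition 5.14]{ENO}; see also \cite[Section 2]{LR}. This is a spherical braided fusion category with a faithful braided tensor functor to $\mathscr B$. Its simple objects are the lifts of the simple objects $X$ of $\mathscr B$, two for each $X$. A lift of $X$ has Frobenius--Perron dimension $\FPdim(X)$, and its squared quantum dimension is the squared norm $|X|^2$.

The braiding embeds $\widetilde{\mathscr B}$ in its Drinfeld center, which is modular \cite{Muger}. So the simple objects of $\widetilde{\mathscr B}$ form an FC set. By faithfulness, a pure braid group has the same image on a product of simple objects of $\mathscr B$ as on the product of their lifts.

\begin{cor}\label{cor:F}
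Let $X$ be a simple object of a braided fusion category, and let $r$ be the rank of the fusion subcategory $\langle X\rangle$ that it generates. The following are equivalent:
\begin{enumerate}[label=\textup{\alph*)}]
\item $P_3$ has finite image on $X\otimes X\otimes Y$ for every simple $Y$ in $\langle X\rangle$;
\item the braid group $B_{r+1}$ has finite image on $X^{\otimes(r+1)}$;
\item $\langle X\rangle$ has property F.
\end{enumerate}
They imply that $\FPdim(Y)^2\in\mathbb Z$ for every simple $Y$ in $\langle X\rangle$. In particular, every braided fusion category with property F is weakly integral.
\end{cor}

\begin{proof}
Clearly c) implies b). Assume b). The set of constituents of $X^{\otimes0},\dots,X^{\otimes k}$ grows strictly with $k$ until it stabilizes. So every simple $Y$ in $\langle X\rangle$ is a summand of $X^{\otimes k}$ for some $k\leq r-1$. Cabling the third strand shows that the image of $P_3$ on $X\otimes X\otimes Y$ is a quotient of a subgroup of the image of $B_{k+2}$ on $X^{\otimes(k+2)}$. The latter embeds in the image of $B_{r+1}$, so a) holds.

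Assume a), and let $\alpha$ be a lift of $X$. The FC set generated by $\alpha$ consists of lifts of simple objects of $\langle X\rangle$, and it contains a lift of each of them. Theorem \ref{thm:main} gives the integrality statement. By Theorem \ref{thm:finite}, $P_n$ has finite image on every product of $n$ simple objects of $\langle X\rangle$. For any object $Z$ of $\langle X\rangle$, the power $Z^{\otimes n}$ is a $P_n$-invariant finite direct sum of such products. As $P_n$ has finite index in $B_n$, c) follows.
\end{proof}

\begin{cor}\label{cor:pu}
Let $\mathscr B$ be a braided fusion category. Suppose that the representation of $P_3$ on $\Hom(Z,X\otimes X\otimes Y)$ is of unitary type for all simple $X,Y,Z$. Then $\mathscr B$ is pseudo-unitary, and in particular it admits a spherical structure.
\end{cor}

\begin{proof}
The corresponding representations for $\widetilde{\mathscr B}$ are subrepresentations of these, so they are of unitary type. Theorem \ref{thm:unitary} gives $|X|^2=\FPdim(X)^2$ for all simple $X$. Hence $\dim\mathscr B=\FPdim\mathscr B$, and a spherical structure exists by \cite[Proposition 8.23]{ENO}.
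\end{proof}

\section{Summary and outlook}

The integrality of quantum dimensions in a local FC set is a special case of a statement about four-point blocks. If the blocks $V(\alpha,\alpha,\beta,\gamma)$ of the set generated by $\alpha$ have finite monodromy, then all its squared dimensions are integers. The proof does not require unitarity, or any information about the monodromy of the primaries outside the set. This is why it applies to braided fusion categories that are not known in advance to be pivotal.

The other half of the conjecture of Naidu and Rowell is not settled here. By Corollary \ref{cor:F}, it is equivalent to the finiteness of the monodromy of the blocks $V(\alpha,\alpha,\beta,\gamma)$ in weakly integral categories, which is a question about local systems on the thrice-punctured sphere. A first step would be a converse to Theorem \ref{thm:unitary}: does $\qd\gamma^2=\fp\gamma^2$ for all $\gamma\in\g$ force the energy $e$ to vanish on $\g$?

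\end{document}
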